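\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\KM}{\mathbf{K}^{\mathrm{M}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\setminus}{\smallsetminus}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\begin{document}
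\title{$\AA^1$-contractibility of affine threefolds with an additive group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth complex affine threefolds with a nontrivial $\GG_a$-action are contractible in the unstable $\AA^1$-homotopy category. They are exactly those whose integral homology is that of a point and whose algebraic quotient is the affine plane. Nothing is assumed about the equations of the threefold, the fixed locus, or the degenerate fibers of the quotient morphism. It follows that a topologically contractible smooth affine threefold with two independent $\GG_a$-actions is $\AA^1$-contractible, and that so is every Koras--Russell threefold with a nontrivial $\GG_a$-action. The proof rests on a construction of Nisnevich-local homotopies from finite germs of the plane, and on a nilpotence property of the $\AA^1$-fundamental group.
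\end{abstract}

\maketitle

\section*{Introduction}

The complex points of an $\AA^1$-contractible variety form a contractible manifold, but the converse fails. Topological contractibility can usually be checked by computing homology and a fundamental group. By contrast, $\AA^1$-contractibility involves sheaves whose sections over all function fields must be controlled. One would therefore like to know which geometric condition separates the two notions.
\medskip

In dimensions at most $2$ the answer is known. Choudhury and Roy \cite{CR} proved that $\AA^2$ is the only $\AA^1$-contractible smooth affine surface in characteristic zero. Dubouloz, Madhavan Vijayalakshmi and {\O}stv{\ae}r \cite{DMO} removed the affineness hypothesis and treated families of curves and surfaces over a base.
\medskip

In dimension $3$, progress has come one family at a time. Hoyois, Krishna and {\O}stv{\ae}r \cite{HKO} showed that the Koras--Russell threefolds of the first and second kind become $\AA^1$-contractible after finitely many $\PP^1$-suspensions. Dubouloz and Fasel \cite{DF} proved that those of the first kind, and certain deformations of them, are $\AA^1$-contractible. Dubouloz, Pauli and {\O}stv{\ae}r \cite{DPO} extended these results to further affine modifications. The unstable problem for the second kind is left open in \cite{DPO} and \cite[\S5.4]{AO}.
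\medskip

All of these threefolds carry a nontrivial action of the additive group. For a factorial affine variety, this amounts to containing an open subset of the form $V\times\AA^1$. We characterize $\AA^1$-contractibility in this whole class.

\medskip
\noindent\textbf{Main Results.}
Let $X$ be a smooth complex affine threefold.
\begin{enumerate}
\item \emph{Characterization.} Suppose that $X$ has a nontrivial $\GG_a$-action. Then $X$ is $\AA^1$-contractible if and only if $X(\CC)$ has the integral homology of a point and $\OO(X)^{\GG_a}$ is a polynomial ring in two variables (Theorem~\ref{main}).
\item \emph{Threefolds with several actions.} Suppose that $X$ has two nontrivial $\GG_a$-actions with different rings of invariants. Then $X$ is $\AA^1$-contractible if and only if $X(\CC)$ is contractible (Corollary~\ref{two}).
\item \emph{Hypersurfaces.} The first result applies to all smooth acyclic hypersurfaces $a(x,z)y=h(x,z,t)$ with $a\neq0$ and $h$ monic in $t$. These include the Koras--Russell threefolds of the first and second kind (Corollary~\ref{hyp}).
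\end{enumerate}

\medskip
The topology of $\GG_a$-actions on contractible threefolds was studied by Kaliman \cite{Ka} and by Kaliman and Saveliev \cite{KS}, and we build on their work. We do not need a classification of these actions. The curve over which the quotient morphism degenerates may have any number of components and arbitrary singularities, and its preimage need not be normal. We do not treat threefolds without $\GG_a$-actions, and we do not decide the Zariski Cancellation Problem for any of the threefolds above.

\medskip
\noindent\textbf{Strategy of proof.}
Let $f\colon X\to\AA^2$ be the quotient morphism, and let $\Gamma\subset\AA^2$ be a curve outside which it is a $\GG_a$-torsor. Over a component of $\Gamma$, the orbits are parametrized by a finite cover of that component. Acyclicity of $X$ forces the ramification of these covers to satisfy a coprimality condition at each singular point of $\Gamma$. It also forces the vanishing of the higher cohomology of every strictly $\AA^1$-invariant sheaf.
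\medskip

The main difficulty is $\AA^1$-connectedness. A line through the generic point of $\AA^2$ need not lift to $X$, because the covers need not split over the residue fields of its intersection points with $\Gamma$. We lift it instead to the $\AA^1$-localization of $X$. The basic observation is that, on a rational curve, the local obstruction at one rational point vanishes if the obstructions at all other points do. Starting from the coprimality condition, we construct finite germs $(\CC^2,0)\to(\CC^2,p)$ which supply enough such curves.
\medskip

It remains to treat the $\AA^1$-fundamental group. We show that it is generated by the images of finitely many maps from $\GG_m$ and $\GG_m\wedge\GG_m$. These generators lie in a group which is both perfect and nilpotent, so they are trivial.

\medskip
\noindent\textbf{Structure of the paper.}
Section~1 collects the facts we use from $\AA^1$-homotopy theory. Section~2 describes the quotient morphism and computes cohomology. Sections~3 and~4 treat $\pi_0^{\AA^1}$ and $\pi_1^{\AA^1}$. Section~5 contains the main theorem, examples and questions.

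\section{Preliminaries}

\subsection*{Conventions}
The base field is $k=\CC$. Sheaves and torsors are taken in the Nisnevich topology, and sheaves are extended by continuity to essentially smooth schemes. We evaluate them only on such schemes, for instance on fields of finite transcendence degree over $k$. An essentially smooth henselian discrete valuation ring with residue field $\kappa$ is isomorphic to the henselization $\kappa[t]^h$ of $\kappa[t]$ at the origin. For a point $P$ of codimension one, $\OO_P$ denotes the \emph{henselian} local ring and $K_P$ its fraction field. We write $H^*(X)$ for the integral cohomology of $X(\CC)$, and call $X$ \emph{acyclic} if $H^*(X)=\ZZ$.

\subsection{Strongly and strictly $\AA^1$-invariant sheaves}
A sheaf of groups is \emph{strongly} $\AA^1$-invariant if its $H^0$ and $H^1$ are $\AA^1$-invariant. An abelian sheaf is \emph{strictly} $\AA^1$-invariant if all its cohomology is. We use the following results of Morel \cite[Chapters 2, 3 and 5--7]{Mo}; see also \cite{Ba}.

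\begin{itemize}
\item[(M1)] The sheaves $\pi_n^{\AA^1}$, $n\geq1$, are strongly $\AA^1$-invariant. Abelian strongly $\AA^1$-invariant sheaves are strictly $\AA^1$-invariant. A pointed $\AA^1$-connected space has a universal covering, which is an $\AA^1$-connected torsor under $\pi_1^{\AA^1}$.
\item[(M2)] Let $G$ be strongly $\AA^1$-invariant and $T$ smooth and connected. Then $G(T)$ is the subgroup of $G(k(T))$ of elements regular in codimension one. The contraction $G_{-1}$, given by $G_{-1}(T)=\ker(\mathrm{ev}_1\colon G(\GG_m\times T)\to G(T))$, is strongly $\AA^1$-invariant.
\item[(M3)] For $M$ strictly $\AA^1$-invariant and $n\geq1$, we have $M_{-n}(k)=\operatorname{Hom}(\KMW_n,M)$. Moreover $\operatorname{End}(\KMW_n)=GW(k)=\ZZ$. Hence every natural endomorphism of the functor $M\mapsto M_{-n}(k)$ is multiplication by an integer.
\item[(M4)] We have $\pi_1^{\AA^1}(S^1\wedge\GG_m^{\wedge2})=\KMW_2$, and $\pi_1^{\AA^1}(S^1\wedge\GG_m)=\pi_1^{\AA^1}(\PP^1)$ is an extension of $\GG_m$ by $\KMW_2$.
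\end{itemize}

A \emph{symbol of weight $n\geq1$} in $G$ is an element of $G_{-n}(k)$, that is, a morphism $\GG_m^n\to G$ which is trivial whenever one coordinate equals $1$. By (M4), a symbol of weight $1$ factors through a homomorphism $\pi_1^{\AA^1}(\PP^1)\to G$. A symbol of weight $2$ is the composite of $(a,b)\mapsto[a][b]$ with a homomorphism $\KMW_2\to G$. We will need the relations
\begin{equation}\label{MW}
[a][a]=[a][-1],\qquad [-1][-1]=0.
\end{equation}
The second holds because $-1=i^2$ in $k$: with $h$ the hyperbolic element, $[-1]=h[i]$ and $h[-1]=[1]=0$.
\medskip

Homotopy purity \cite[Theorem 3.2.23]{MV}, applied to maps into $BG$, has the following consequence.

\begin{itemize}
\item[(R)] Let $T$ be essentially smooth and let $t\in\OO(T)$ be an equation of a smooth divisor $E$. Pairs consisting of a $G$-torsor on $T$ and a section over $T\setminus E$ are classified by a \emph{residue} in $G_{-1}(E)$, compatible with transversal pullback. In particular each $g\in G(T\setminus E)$ has a residue $\partial g$, and $\partial g=\partial g'$ if and only if $g\in G(T)g'$. For $r\in G_{-1}(T)$ we have $\partial(r(t))=r|_E$.
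\end{itemize}

\subsection{Gluing along the affine line}
Let $X$ be a smooth connected variety, let $Z$ be its $\AA^1$-localization, and put $\cP=\pi_0^{\AA^1}(X)$. Let $\OO$ be a henselian discrete valuation ring with fraction field $K$. We call a class in $\cP(K)$ \emph{unramified} if it comes from $\cP(\OO)$. The next two lemmas are versions of the ghost homotopies and of the generic point criterion of Balwe, Hogadi and Sawant \cite{BHS15,BHS23}.

\begin{lemma}\label{glue}
Let $F$ be a field, $V\subset\AA^1_F$ a dense open subset and $c\colon V\to X$ a morphism. Assume that the class of $c$ in $\cP(K_P)$ is unramified for every $P\in\AA^1_F\setminus V$. Then there is $c_0\in\cP(F)$ such that $c$ sends every field-valued point of $V$ to the class induced by $c_0$.
\end{lemma}

\begin{proof}
By Nisnevich excision, $Z(\AA^1_F)$ is the homotopy fiber product of $Z(V)$ and $\prod_PZ(\OO_P)$ over $\prod_PZ(K_P)$. On henselian local rings, $\pi_0Z$ agrees with $\cP$. So $c$ extends to a point of $Z(\AA^1_F)\simeq Z(F)$.
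\end{proof}

\begin{lemma}\label{generic}
If the generic point of $X$ has the same class in $\cP(k(X))$ as a point $x_0\in X(k)$, then $X$ is $\AA^1$-connected.
\end{lemma}

\begin{proof}
We show by induction on the codimension that every $x\in X$ has the class of $x_0$ over its residue field $\kappa$. Choose an arc $\Spec\kappa[t]^h\to X$ through $x$ whose generic point maps to a point of smaller codimension. By induction and excision, the arc glues with the constant map $x_0$ on $\AA^1_\kappa\setminus\{0\}$ to a point of $Z(\AA^1_\kappa)$. Its values at $0$ and $1$ are $x$ and $x_0$. Since $X\to\cP$ is an epimorphism, $\cP$ is trivial on all fields. This implies $\AA^1$-connectedness \cite[Lemma 6.1.3]{Mo05}.
\end{proof}

A smooth variety $S$ is \emph{$\AA^1$-uniruled} if there is a dominant morphism $\AA^1\times T\to S$, with $T$ smooth and connected, which does not factor through $T$. Its logarithmic Kodaira dimension is then $-\infty$. The following is a variant of a result of Choudhury and Roy \cite{CR}.

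\begin{lemma}\label{uniruled}
If $X$ is $\AA^1$-connected and dominates a smooth variety $S$ of positive dimension, then $S$ is $\AA^1$-uniruled.
\end{lemma}

\begin{proof}
For connected $T$, let $\mathcal F(T)$ be obtained from $S(T)$ by identifying all non-dominant morphisms to one point. Dominance is preserved and detected by \'etale pullback, so $\mathcal F$ defines a sheaf. If $S$ is not $\AA^1$-uniruled, then $\mathcal F$ is $\AA^1$-invariant. Hence $X\to\mathcal F$ factors through $\cP=*$, which contradicts the dominance of $X\to S$.
\end{proof}

\section{Additive group actions on acyclic threefolds}

In Sections 2--4, $X$ is a smooth acyclic affine threefold with a $\GG_a$-action such that $\OO(X)^{\GG_a}=k[x,y]$ is a polynomial ring. We denote the quotient morphism by $f\colon X\to\AA^2$.

\subsection{Geometry of the quotient morphism}
The analysis in this subsection is close to that of \cite{Ka,KS}. Since $X$ is acyclic, $\OO(X)$ is factorial and its units are constant \cite{Fu}. The subring $k[x,y]$ is factorially closed, being the kernel of a locally nilpotent derivation. After dividing this derivation by an invariant, we may assume that no divisor is fixed pointwise.
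\medskip

Let $\Gamma_i=\{\gamma_i=0\}$ be an irreducible curve in $\AA^2$. By factorial closedness, $\gamma_i$ is prime in $\OO(X)$ and $\Delta_i=f^{-1}(\Gamma_i)$ dominates $\Gamma_i$. Every invariant prime divisor has an invariant equation, so it is of this form. In particular the nonempty fibers of $f$ are curves, and $f$ is flat.
\medskip

The action on $\Delta_i$ is nontrivial, so $\Delta_i$ contains an invariant open cylinder over a curve. An integral affine curve which contains an affine line as an open subset is equal to it. Thus the cylinder contains the generic fiber of $\Delta_i\to\Gamma_i$. Over a smooth dense open subset $\Gamma_i^\circ\subset\Gamma_i$ we therefore have
\begin{equation}\label{cyl}
\Delta_i^\circ:=f^{-1}(\Gamma_i^\circ)\cong C_i^\circ\times\AA^1,
\end{equation}
where $C_i^\circ$ is connected and $C_i^\circ\to\Gamma_i^\circ$ is finite \'etale of some degree $n_i$. The morphism $f$ is smooth along $\Delta_i^\circ$. Let $\Gamma_i^\nu$ be the normalization of $\Gamma_i$, and let $C_i\to\Gamma_i^\nu$ be the finite morphism of smooth affine curves extending this cover.
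\medskip

The morphism $f$ is a $\GG_a$-torsor over a dense open set, and also over the generic point of every curve with $n_i=1$. Let $\Gamma=\bigcup_{i\in I}\Gamma_i=\{\gamma=0\}$ be the reduced union of the finitely many curves with $n_i\geq2$ and of finitely many lines, chosen so that $f$ is a torsor over $U=\AA^2\setminus\Gamma$. We are free to add more lines. Since $U$ is affine, $f^{-1}(U)\cong U\times\AA^1$.
\medskip

Fix a finite set $\Sigma\subset\Gamma$, containing the singular points, such that \eqref{cyl} holds with $\Gamma_i^\circ=\Gamma_i\setminus\Sigma$. Put $\Delta=f^{-1}(\Gamma)$ and $L=f^{-1}(\Sigma)$, and let $\cL$ be the set of irreducible components of $L$. We write $\Gamma^\nu$, $\Gamma^\circ$, $C$, $C^\circ$ for the disjoint unions over $I$. For a closed point $b\in\Gamma^\nu$, let $g_b$ be the greatest common divisor of the ramification indices of $C\to\Gamma^\nu$ at the points over $b$.
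\medskip

The localization sequences for $\Sigma\subset\Gamma$ and $L\subset\Delta$, together with the Thom isomorphisms, give a morphism of two-term complexes
\begin{equation}\label{top}
f^*\colon\bigl[H^1(\Gamma^\circ)\to\ZZ^\Sigma\bigr]\longrightarrow\bigl[H^1(C^\circ)\to\ZZ^{\cL}\bigr].
\end{equation}
These complexes compute $H^q_\Gamma(\AA^2)$ and $H^q_\Delta(X)$ for $q=3,4$.

\begin{prop}\label{structure}
The morphism \eqref{top} is a quasi-isomorphism. Moreover:
\begin{enumerate}
\item the normalization of $L$ is a disjoint union of affine lines and maps bijectively onto $L$;
\item every $\Gamma_i^\nu$ and every $C_i$ is isomorphic to $\AA^1$;
\item if $b\neq b'$ lie over the same point of $\Gamma$, then $g_b$ and $g_{b'}$ are coprime.
\end{enumerate}
\end{prop}

\begin{proof}
Both $f$ and its restriction over $U$ induce isomorphisms in cohomology. Hence $H^*_\Gamma(\AA^2)\cong H^*_\Delta(X)$, which is the first assertion. For $q=5,6$ we also get $H^q_L(X)=H^q_\Delta(X)=0$. By duality $H^1_c(L;\mathbb Q)=0$, and (1) follows.
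\medskip

A class $\xi\in H^1(C_i)$ is a cocycle in the right-hand complex. Indeed, it pulls back to the normalization of $\Delta_i$, and cap product with the fundamental class gives an extension to $H_3^{\mathrm{BM}}(\Delta)=H^3_\Delta(X)$. So $\xi=f^*\eta$ for some $\eta\in H^1(\Gamma^\circ)$. Pullback multiplies residues by ramification indices, so $\eta$ has no residue at any point of $\Gamma^\nu$. Thus the injection $H^1(\Gamma_i^\nu)\to H^1(C_i)$ is an isomorphism.

Suppose $n_i\geq2$, and let $\chi$ be the common Euler characteristic of the two curves. The Hurwitz formula gives $(n_i-1)\chi\geq0$. If $\chi=0$, the cover is an unramified cover of $\GG_m$ of degree $n_i$, and is not an isomorphism on $H^1$. Hence $\chi=1$. The components with $n_i=1$ are lines by construction. This proves (2).
\medskip

By (2), classes in $H^1(\Gamma^\circ)$ and $H^1(C^\circ)$ are freely determined by their residues at the finite punctures. Let $\eta$ have residue $1$ at $b$, residue $-1$ at $b'$, and no other residue. It is a cocycle. If a prime $\ell$ divides $g_b$ and $g_{b'}$, then $f^*\eta/\ell$ is an integral cocycle, so it lies in the image of $f^*$. Then $\eta$ is divisible by $\ell$, which is false.
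\end{proof}

\subsection{Cohomology of strictly $\AA^1$-invariant sheaves}

\begin{prop}\label{coh}
For every strictly $\AA^1$-invariant sheaf $M$ and every $q>0$, we have $H^q(X,M)=0$.
\end{prop}

\begin{proof}
It suffices to show that $H^*_\Gamma(\AA^2,M)\to H^*_\Delta(X,M)$ is an isomorphism. We use the following fact repeatedly. If $V$ is the complement of $r$ points in $\AA^1$, then $H^q(V,M_{-n})=0$ for $q>0$, and the choice of a base point gives a natural splitting $M_{-n}(V)=M_{-n}(k)\oplus M_{-n-1}(k)^r$.
\medskip

Let $L_0$ be the set of singular points of the reduced curve $L$. By purity and Proposition~\ref{structure}(1), $H^*_L(X,M)$ is computed by a complex
\[
M_{-2}(k)^{\cL}\oplus M_{-3}(k)^{L_0}\longrightarrow M_{-3}(k)^{L_0}
\]
in degrees $2$ and $3$. By (M3), the differential is an integer matrix on the second summand. Taking $M=\KM_3$ shows that this matrix is the identity up to signs. So $H^*_L(X,M)$ is naturally isomorphic to $M_{-2}(k)^{\cL}$, placed in degree $2$.
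\medskip

Trivialize the normal bundles of $\Gamma_i^\circ$ and $\Delta_i^\circ$ by $\gamma_i$. By purity, we must then show that
\[
0\to M_{-1}(\Gamma^\circ)\xrightarrow{\ d\ }M_{-1}(C^\circ)\oplus M_{-2}(k)^\Sigma\longrightarrow M_{-2}(k)^{\cL}\to0
\]
is exact. The map $d$ is injective on the subgroup $R=M_{-1}(k)^I$ of locally constant sections, so we may divide by the exact subcomplex $R\to dR$. By Proposition~\ref{structure}(2), each term of the quotient is naturally a finite sum of copies of $M_{-2}(k)$. By (M3), the quotient is $D\otimes M_{-2}(k)$ for a bounded complex $D$ of free abelian groups which does not depend on $M$.
\medskip

To identify $D$, take $M=\KM_2$, so that $M_{-1}=\GG_m$ and $M_{-2}=\ZZ$. The differentials are then given by pullback of functions, divisors of functions, and flat pullback of cycles. On the curves $\Gamma_i^\circ$ and $C_i^\circ$, units modulo constants are identified with $H^1$. The cycle class map therefore identifies $D$ with the cone of \eqref{top}. Hence $D$ is exact, and so split exact.
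\end{proof}

\section{$\AA^1$-connectedness of acyclic threefolds over the plane}

We keep the notation of Section~2 and put $\cP=\pi_0^{\AA^1}(X)$. For a field $K$ and a point $Q\in U(K)$, the lifts of $Q$ to $X$ form an affine line. They define a single class $[Q]\in\cP(K)$.

\subsection{Rational curves with one unknown obstruction}
Since $f$ is smooth along each $\Delta_i^\circ$, Hensel's lemma gives the following lifting property.
\begin{itemize}
\item[(H)] Let $\OO$ be a henselian local ring. A morphism $\Spec\OO\to\AA^2$ lifts to $X$ if its restriction to the closed point factors through $C^\circ\to\AA^2$. This applies in particular when the closed point maps to a $k$-point of $\Gamma^\circ$.
\end{itemize}

For an algebraic extension $E$ of $k(\Gamma_i)$, let $\OO_E$ be the unramified extension with residue field $E$ of the henselian local ring of $\AA^2$ along $\Gamma_i$. Let $K_E$ be its fraction field.

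\begin{defn}
The extension $E$ is \emph{good} if the class of the tautological point of $U(K_E)$ is unramified.
\end{defn}

Consider a henselian discrete valuation ring $\OO$ and a morphism $\Spec\OO\to\AA^2$ sending the generic point into $U$ and the closed point to the generic point of $\Gamma_i$. If the residue field of $\OO$ contains $E$, this morphism factors through $\Spec\OO_E$. So its generic class is unramified whenever $E$ is good. In particular, algebraic extensions of good fields are good. By (H), the field $k(C_i)$ is good. Our aim is to show that $k(\Gamma_i)$ itself is good.
\medskip

Choose linear coordinates $x,y$ such that $\Gamma$ is finite over both axes. Call a vertical line $x=x_0$ \emph{general} if it avoids $\Sigma$ and $x\colon C\to\AA^1$ is \'etale over $x_0$. Define general horizontal lines in the same way. Put $Y=\PP^1\times\PP^1$. Let $\Sigma'\subset Y$ be the finite set consisting of $\Sigma$ and of the points at infinity which lie on the closure of no general line.

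\begin{lemma}\label{infinity}
Let $K$ be a field with a henselian valuation, trivial on $k$, with residue field $k$. If $Q\in U(K)$ specializes to a point of $Y\setminus(\AA^2\cup\Sigma')$, then $[Q]$ comes from $\cP(k)$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $Q$ specializes to $(x_0,\infty)$, where the line $x=x_0$ is general. By Hensel's lemma, the vertical line $x=x(Q)$ over $K$ meets $\Gamma$ only in images of $K$-points of $C^\circ$. By (H) and Lemma~\ref{glue}, we have $[Q]=[(x(Q),y_0)]$ whenever $y_0\in k$ and $(x_0,y_0)\in U$. Choose $y_0$ so that the line $y=y_0$ is general, and apply the same argument to this line over $k$.
\end{proof}

Let $F$ be the fraction field of $k[\varepsilon]^h$. Let $\Phi\colon\PP^1_F\to Y$ be a morphism sending the generic point into $U$. We call a closed point $P$ with $\Phi(P)\notin U$ a \emph{puncture}. Its residue field $\kappa(P)$ is a henselian discretely valued field, so $\Phi(P)$ specializes to a point of $Y(k)$, the \emph{center} of $P$. We call $P$ \emph{harmless} in either of the following cases:
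\begin{itemize}
\item its center is not in $\Sigma'$;
\item $\Phi(P)$ is the generic point of some $\Gamma_i$, and $\kappa(P)$ contains a good extension of $k(\Gamma_i)$.
\end{itemize}

\begin{prop}\label{handle}
Assume that every puncture of $\Phi$ is harmless, except possibly one $F$-rational point $P_0$. Then the classes $[\Phi(\lambda)]$ of all field-valued points $\lambda$ of $\Phi^{-1}(U)\setminus\{P_0\}$ are induced by one element of $\cP(F)$. In particular, the class of $\Phi$ is unramified at $P_0$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{glue} to $\PP^1_F\setminus\{P_0\}\cong\AA^1_F$. We must check that the class of $\Phi$ is unramified at each harmless puncture $P$. In the second case this was observed above. In the first case, compose the valuation of $K_P$ with that of $\kappa(P)$. The result is a henselian valuation of $K_P$ with residue field $k$, whose ring is contained in $\OO_P$. If the center lies in $\Gamma^\circ$, we apply (H) to this ring. Otherwise the center is at infinity, and Lemma~\ref{infinity} applies.
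\end{proof}

\subsection{Branches of the curve $\Gamma$}
For a closed point $b\in\Gamma^\nu$, let $E_b$ be the fraction field of the henselian local ring of $\Gamma^\nu$ at $b$. It has a unique extension of each degree $m\geq1$. Let $M_b$ be the set of those $m$ for which this extension is good. Then $M_b$ is stable under taking multiples, and it contains the ramification indices of $C$ over $b$.
\medskip

Let $p\in\Gamma$ and let $\varphi\colon(\CC^2,0)\to(\CC^2,p)$ be a finite analytic germ. Each branch $T$ of $\varphi^{-1}(\Gamma)$ maps onto a branch $b$ of $\Gamma$ with some degree. We call $T$ \emph{admissible} if this degree lies in $M_b$.

\begin{lemma}\label{germ}
Let $T_0$ be a smooth branch of $\varphi^{-1}(\Gamma)$ along which $\varphi$ is generically \'etale. If all other branches are admissible, then so is $T_0$.
\end{lemma}

\begin{proof}
Choose coordinates $(\varepsilon,\lambda)$ on the source such that the axis $\varepsilon=0$ is transversal to $T_0$ and is not a branch of $\varphi^{-1}(\Gamma)$. Let $\varphi_{1,N},\varphi_{2,N}$ be the Taylor polynomials of degree $N$ of the components of $\varphi$. Define $\Phi=(\Phi_1,\Phi_2)\colon\PP^1_F\to Y$ by
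\[
\Phi_j=\frac{\varphi_{j,N}(\varepsilon,\lambda)+\lambda^NA_j(\lambda)}{1+\lambda^NB_j(\lambda)},
\]
where $A_j,B_j\in k[\lambda]$ are general polynomials of the same positive degree. Then $\Phi$ extends over $\varepsilon=0$. For each $\lambda_0\in\PP^1\setminus\{0\}$, the condition $\Phi(0,\lambda_0)\in\Sigma'$ has codimension two in the coefficients of the $A_j$ and $B_j$. Thus, for a general choice, all punctures which do not specialize to $\lambda=0$ are harmless.
\medskip

The other punctures correspond to the roots of the Weierstrass polynomial of $\gamma\circ\Phi$ over $k((\varepsilon))$. As $N\to\infty$, these roots converge, with multiplicities, to those of $\gamma\circ\varphi$. Let $\lambda'$ be a root for $\Phi$, defining a puncture $P$. Let $\lambda''$ be the nearby root for $\varphi$, belonging to a branch $T$ over $b$. For $N$ large, $\Phi(\lambda')$ is close to $\varphi(\lambda'')$. It therefore lies on the same branch $b$, and a uniformizer of $b$ has the same valuation at both points. By Krasner's lemma, $k((\varepsilon))(\lambda'')\subset k((\varepsilon))(\lambda')$. Hence $[\kappa(P):E_b]$ is a multiple of the degree of $T$, and $P$ is harmless if $T\neq T_0$.
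\medskip

The branch $T_0$ gives a simple root in $k((\varepsilon))$. So it gives a single $F$-rational puncture $P_0$, at which $\gamma\circ\Phi$ has a simple zero. The field $E=\kappa(P_0)$ has the same degree over the corresponding $E_b$ as $T_0$ has over $b$, and $\OO_{P_0}=\OO_E$. By Proposition~\ref{handle}, $E$ is good.
\end{proof}

\begin{lemma}\label{gcd}
The greatest common divisor of $M_b$ lies in $M_b$. In particular $g_b\in M_b$.
\end{lemma}

\begin{proof}
Let $c(\tau)$ be a primitive parametrization of the branch $b$, centered at $p$. Let $\mathbf n$ be a vector transversal to its tangent line. The germ $\psi(\tau,w)=c(\tau)+w\mathbf n$ is finite, and it is generically \'etale along $w=0$. Let $T_j$ be the other branches of $\psi^{-1}(\Gamma)$. Let $\alpha_j\leq\infty$ and $\beta_j<\infty$ be the orders of $\tau$ and $w$ on $T_j$. Fix an integer $e$ which lies in $M_{b'}$ for every branch $b'$ at $p$.
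\medskip

Put $m_1=\gcd M_b$. Choose a finite subset of $M_b$ with greatest common divisor $m_1$, and let $\mu$ be its maximum. Every large multiple of $m_1$ is a sum of elements of this subset. We can therefore choose $m_2,\dots,m_r$ in it, with repetitions, such that $r>\mu\beta_j$ for all $j$ and such that $N=m_1+\dots+m_r$ is divisible by $e\prod_j\beta_j$. Consider the finite germ
\[
\varphi(u,v)=\psi\Bigl(u,\ \prod_{i=1}^r(v^{m_i}-iu)\Bigr).
\]
Its branches over $w=0$ are the smooth curves $v^{m_i}=iu$. The germ is generically \'etale along them, and their degrees over $b$ are the $m_i$.
\medskip

Let $T$ be a branch of degree $d$ over some $T_j$. On $T$ we have $\ord u=d\alpha_j$, and the product has order $d\beta_j$. If $m_i\ord v\geq\ord u$ for some $i$, then each of the $r$ factors has order at least $d\alpha_j/\mu$. This contradicts $r>\mu\beta_j$. Hence $d\beta_j=N\ord v$, so $e$ divides $d$ and $T$ is admissible. Lemma~\ref{germ} now gives $m_1\in M_b$.
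\end{proof}

The next lemma is where coprimality is used. Its proof follows the resolution of a plane curve, with each blow-up replaced by a finite map which approximates it.

\begin{lemma}\label{coprime}
Let $T_1,\dots,T_r$ be distinct branches at the origin of $\CC^2$, and let $g_1,\dots,g_r$ be pairwise coprime positive integers. There is a finite germ $\varphi\colon(\CC^2,0)\to(\CC^2,0)$ such that:
\begin{enumerate}
\item $\varphi^{-1}(T_1)$ has a smooth branch of degree $1$ along which $\varphi$ is generically \'etale;
\item for each $j$, every other branch of $\varphi^{-1}(T_j)$ has degree divisible by $g_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of point blow-ups needed to make the strict transform of $T_1$ smooth and disjoint from those of the other branches. This number depends only on finite jets of parametrizations of the branches. If it is zero, take the identity.
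\medskip

Otherwise, choose coordinates in which $T_1$ is tangent to the first axis. Let $(\xi_j(s),\eta_j(s))$ be a primitive parametrization of $T_j$, with orders $(\alpha_j,\beta_j)$. Put $J=\{j:\beta_j>\alpha_j\}$, so that $1\in J$. For a large integer $m$, consider the finite germ
\[
\psi(u,v)=(u+v^m,\ uv).
\]
The branches of $\psi^{-1}(T_j)$ correspond to the irreducible factors of
\[
v^{m+1}-\xi_j(s)\,v+\eta_j(s)\in k((s))[v].
\]
The degree of a branch is the degree of the factor. It is therefore divisible by the denominator of the order of its roots.
\medskip

We read these orders from the Newton polygon. If $j\notin J$, all roots have order $\beta_j/(m+1)$. If $j\in J$, there are $m$ roots of order $\alpha_j/m$, and one simple root
\[
v=\frac{\eta_j}{\xi_j}\bigl(1+O(s^{m-\alpha_j})\bigr).
\]
This last root defines a branch $T_j'$ of degree $1$ along which $\psi$ is generically \'etale. By the Chinese remainder theorem, we can choose $m$ arbitrarily large such that a high power of $\prod_{j\in J}g_j$ divides $m$ and a high power of $\prod_{j\notin J}g_j$ divides $m+1$. Then every branch over $T_j$, other than $T_j'$, has degree divisible by $g_j$.
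\medskip

As $m\to\infty$, the parametrization of $T'_j$ converges to $(\xi_j,\eta_j/\xi_j)$, which parametrizes the strict transform of $T_j$. So the induction hypothesis applies to the branches $T_j'$ and the integers $g_j$, for $j\in J$. It gives a germ $\varphi'$. Since degrees multiply, $\varphi=\psi\circ\varphi'$ has the required properties.
\end{proof}

\begin{prop}\label{branches}
For every closed point $b\in\Gamma^\nu$, the field $E_b$ is good.
\end{prop}

\begin{proof}
Apply Lemma~\ref{coprime} to the branches $b'$ of $\Gamma$ at the image of $b$, with $T_1=b$ and with the integers $g_{b'}$. These are pairwise coprime by Proposition~\ref{structure}(3). By Lemma~\ref{gcd}, all branches of $\varphi^{-1}(\Gamma)$ other than the distinguished one are admissible. Lemma~\ref{germ} gives $1\in M_b$.
\end{proof}

\subsection{From the branches to the generic point}

\begin{prop}\label{components}
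For every $i\in I$, the field $k(\Gamma_i)$ is good.
\end{prop}

\begin{proof}
By Proposition~\ref{structure}(2), $\Gamma_i$ has a birational polynomial parametrization $c(\lambda)=(\xi(\lambda),\eta(\lambda))$. Write
\[
\gamma\bigl(\xi(\lambda),\eta(\lambda)+\delta\bigr)=\sum_{j\geq1}h_j(\lambda)\,\delta^j.
\]
Here $h_1\neq0$, since $\gamma$ is reduced and $\Gamma_i$ is not vertical. Choose a nonzero $q\in k[\lambda]$ with $\deg q\geq\deg h_j$ for all $j$, such that the line $x=\xi(\lambda_0)$ is general for every root $\lambda_0$ of $q$. Define $\Phi\colon\PP^1_F\to Y$ by
\[
\Phi(\lambda)=\Bigl(\xi(\lambda),\ \eta(\lambda)+\frac{\varepsilon}{q(\lambda)}\Bigr).
\]

Let $P\neq\infty$ be a puncture. The coordinate $\lambda(P)$ cannot have negative valuation: for $\delta=\varepsilon/q$, the term $h_1\delta$ would then have smaller valuation than all the others. So $\lambda(P)$ specializes to some $\lambda_0\in k$. If $q(\lambda_0)=0$, the center of $P$ lies on the closure of a general vertical line, hence outside $\Sigma'$. If $q(\lambda_0)\neq0$, then $\Phi(P)$ is a nonconstant point of $\Gamma$ with center in $\AA^2$. So $\kappa(P)$ contains some $E_b$, which is good by Proposition~\ref{branches}. Thus Proposition~\ref{handle} applies with $P_0=\infty$.
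\medskip

It follows that the generic class of $\Phi$ is induced by $[\Phi(\lambda_1)]\in\cP(F)$ for a general $\lambda_1\in k$. Since $c(\lambda_1)\in\Gamma^\circ$, property (H) shows that this class comes from $\cP(k[\varepsilon]^h)$. The generic class of $\Phi$ is therefore unramified along the divisor $\varepsilon=0$ of the $(\varepsilon,\lambda)$-plane. Finally, $\Phi$ is \'etale at the generic point of this divisor and maps it birationally onto $\Gamma_i$. So the henselian local ring of the divisor is $\OO_{k(\Gamma_i)}$.
\end{proof}

\begin{theorem}\label{connected}
The threefold $X$ is $\AA^1$-connected.
\end{theorem}

\begin{proof}
The generic vertical line, defined over $k(x)$, meets $\Gamma$ at the generic points of its components. By Proposition~\ref{components} and Lemma~\ref{glue}, the generic point of $U$ has the class of $(x,y_0)$ for a general $y_0\in k$. By (H) and Lemma~\ref{glue} applied to the line $y=y_0$, this is the class of a $k$-point. We conclude by Lemma~\ref{generic}.
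\end{proof}

\section{$\AA^1$-fundamental groups generated by symbols}

Proposition~\ref{coh} shows that $\pi_1^{\AA^1}(X)$ has no nonzero homomorphism to a strictly $\AA^1$-invariant sheaf. We must deduce that it is trivial. Related questions on the Hurewicz map and on lower central series are studied in \cite{CH,ABH,Hur,Sph}. The argument below does not use their main results.

\subsection{Subsheaves defined by maps from tori}
Let $G$ be a strongly $\AA^1$-invariant sheaf of groups.

\begin{lemma}\label{tame}
Let $(\OO,\mathfrak m)$ be a henselian discrete valuation ring with fraction field $K$. Let $\omega\in G(\GG_m^n)$, and let $a,a'\in(K^*)^n$ satisfy $a_j/a_j'\in1+\mathfrak m$ for all $j$. Then $\omega(a)\omega(a')^{-1}$ lies in $G(\OO)$ and specializes to $1$.
\end{lemma}

\begin{proof}
Let $t$ be a uniformizer and $\kappa$ the residue field. Let $T\subset\Spec\OO[s_1,\dots,s_n]$ be the open set where all $1+ts_j$ are invertible. It contains the divisor $E=\{t=0\}=\AA^n_\kappa$. Put
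\[
g=\omega\bigl(a_1'(1+ts_1),\dots,a_n'(1+ts_n)\bigr)\,\omega(a')^{-1}\in G(T\setminus E).
\]
The residue $\partial g\in G_{-1}(\AA^n_\kappa)$ is constant, and it is trivial at $s=0$. Hence $g\in G(T)$. For the same reason $g|_E=1$. Now restrict to the section of $T$ defined by $a$.
\end{proof}

A \emph{monomial system} is a family of subgroups $W_n\subset G(\GG_m^n)$ which is stable under pullback by all maps $\GG_m^m\to\GG_m^n$ whose components are Laurent monomials with coefficients in $k^*$. Given one, put
\[
N(K)=\{\omega(a): n\geq1,\ \omega\in W_n,\ a\in(K^*)^n\}
\]
for every field $K$. This is a subgroup of $G(K)$. For $T$ connected and essentially smooth with function field $K$, put $N(T)=G(T)\cap N(K)$. Call $g\in G(K)$ \emph{tame on $T$} if $g\in G(\OO_P)N(K_P)$ for every point $P\in T$ of codimension one.

\begin{prop}\label{subsheaf}
With this notation:
\begin{enumerate}
\item $N$ is a subsheaf of $G$, and $N(\GG_m^n)=W_n$;
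\item if $T$ is an affine line over a field, or is henselian local, then every $g$ which is tame on $T$ lies in $G(T)N(K)$;
\item sections of the sheaf of sets $G/N$ are determined by their generic germs, and $G/N$ is $\AA^1$-invariant.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We first show that $N$ is stable under specialization. It suffices to treat $\OO=\kappa[t]^h$ and an element $\omega(a)\in G(\OO)$ with $\omega\in W_n$. Let $a_j'=c_jt^{m_j}$, with $c_j\in\kappa^*$, be the leading term of $a_j$. By Lemma~\ref{tame}, $\omega(a')$ is regular at $t=0$ and has the same specialization as $\omega(a)$. It is also regular on $\GG_{m,\kappa}$. So it is constant, equal to its value $\omega(c)\in N(\kappa)$ at $t=1$. Thus $N$ is a subpresheaf. It is a sheaf because Nisnevich covers have generic sections.

Now let $g=\omega(a)\in N(\GG_m^n)$, where the entries of $a$ are rational functions of the coordinates $u_1,\dots,u_n$. Let $a'$ consist of their leading terms with respect to $u_1$. Over $k(u_2,\dots,u_n)$, the element $g\,\omega(a')^{-1}$ is regular on the whole $u_1$-line and equals $1$ at the origin. Hence $g=\omega(a')$. Repeating this for $u_2,\dots,u_n$ makes all entries monomials, so $g\in W_n$.
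\medskip

(2) For $T=\AA^1_\kappa$ we use the reduction of degrees of Milnor and Tate \cite{Mi}. Let $P$ be a monic irreducible polynomial of maximal degree at which $g$ is not regular. Write $g=h\,\omega(a)$ with $h\in G(\OO_P)$ and $\omega\in W_n$. Choose $a'_j=P^{m_j}c_j(t)$ with $\deg c_j<\deg P$ and $a_j/a'_j\equiv1$ modulo $P$. By Lemma~\ref{tame}, $g\,\omega(a')^{-1}$ is regular at $P$. It is still tame, and any new irregular points have smaller degree. After finitely many steps we reach an element of $G(\AA^1_\kappa)=G(\kappa)$.

Let now $T$ be henselian local, and let $D$ be the divisor along which $g$ is not regular. Gabber's presentation lemma \cite[Theorem 3.1.1]{CHK} gives a henselian local scheme $V$ and an essentially \'etale morphism $T\to\AA^1_V$, which is a Nisnevich neighborhood of a copy of $D$ finite over $V$. Glue the trivial torsors on $T$ and $\AA^1_V\setminus D$ by means of $g$. The result is trivial, since $H^1(\AA^1_V,G)=*$. So $g=hg'$ with $h\in G(T)$ and $g'\in G(\AA^1_V\setminus D)$.

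The element $g'$ is tame on the affine line over $k(V)$. By the first case, $g'=g_0\nu$ with $g_0\in G(k(V))$ and $\nu\in N(k(V)(t))$. Choose $t_0\in k$ such that the section $t=t_0$ avoids $D$. Then $\nu$ is regular at $t_0$, and $\nu(t_0)\in N(k(V))$ by (1). Therefore
\[
g=\bigl(h\,g'(t_0)\bigr)\bigl(\nu(t_0)^{-1}\nu\bigr)\in G(T)N(K).
\]

(3) The first assertion follows from $N(T)=G(T)\cap N(K)$. It reduces $\AA^1$-invariance to the case of a line over a field $\kappa$. The generic germ of a section of $G/N$ over $\AA^1_\kappa$ is represented by a tame element, hence by an element of $G(\kappa)$.
\end{proof}

\subsection{A nilpotence argument}
Let $\sigma_1,\dots,\sigma_m$ be symbols in $G$, each of weight $1$ or $2$. Let $W_n$ be generated by the values of the $\sigma_j$ on monomials. Both $(W_n)$ and $([W_n,W_n])$ are monomial systems. We denote the associated subsheaves by $N_1$ and $N_2$. For every field $K$, the group $N_2(K)$ is the commutator subgroup of $N_1(K)$.

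\begin{lemma}\label{nilpotent}
Let $K$ be a field and $\Lambda\subset K^*$ a finitely generated subgroup. The subgroup of $G(K)$ generated by the values of the $\sigma_j$ on elements of $\Lambda$ is nilpotent.
\end{lemma}

\begin{proof}
An iterated commutator of length $w$ in these values and their inverses is the value, on elements of $\Lambda$, of a symbol $\sigma$ of weight at least $w$. Let $\Lambda_0$ be a finite symmetric generating set of $\Lambda$. We show that all such values are trivial when $w>2|\Lambda_0|$.

We have
\[
\sigma(aa',\dots)=\sigma'(a,a',\dots)\,\sigma(a,\dots)\,\sigma(a',\dots),
\]
where this identity defines a symbol $\sigma'$ of weight one more. By induction on word lengths, we may thus assume that all entries lie in $\Lambda_0$. Some entry $a$ then occurs three times. With respect to any two of its variables, $\sigma$ is a symbol of weight $2$ in a contraction of $G$, so it satisfies \eqref{MW}. Hence
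\[
\sigma(a,a,a,\dots)=\sigma(a,-1,a,\dots)=\sigma(a,-1,-1,\dots)=1.\qedhere
\]
\end{proof}

\begin{prop}\label{perfect}
Assume that $G=N_1$, and that every homomorphism from $G$ to a strictly $\AA^1$-invariant sheaf is zero. Then $G$ is trivial.
\end{prop}

\begin{proof}
The sheaf $M=G/N_2$ is abelian and $\AA^1$-invariant by Proposition~\ref{subsheaf}. We first show that it is strictly $\AA^1$-invariant.

The image in $M$ of a strictly $\AA^1$-invariant sheaf is strictly $\AA^1$-invariant (compare \cite{ABH}). Indeed, the image is $\AA^1$-invariant as a subsheaf of $M$. The cohomology sequence then shows that the kernel is strongly $\AA^1$-invariant, hence strictly so by (M1), and the claim follows. This applies to any homomorphism $\KMW_2\to M$. A homomorphism $\pi_1^{\AA^1}(\PP^1)\to M$ factors through an extension of $\GG_m$ by the image of $\KMW_2$. This extension embeds in $\GG_m\times M$, so it is abelian and strictly $\AA^1$-invariant. Consequently the homomorphisms attached to the $\sigma_j$ generate a strictly $\AA^1$-invariant subsheaf $A\subset M$, and $A=M$ on fields.

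Let $\OO=\kappa[t]^h$. By (R), an element of $M(\OO)$ can be written $a+r(t)$ with $a\in A(\OO)$ and $r\in A_{-1}(\kappa)$. Then $r$ extends to a section of $M$ over $\AA^1_\kappa$, so $r=0$. By (M2) we get $A=M$. The hypothesis now gives $M=0$, that is, $G=N_2$.
\medskip

By Proposition~\ref{subsheaf}(1), each $\sigma_j$ is therefore a product of commutators of words in values of the $\sigma_i$ on monomials. Let $\Lambda\subset k(u_1,u_2)^*$ be generated by $u_1$, $u_2$ and the finitely many coefficients of these monomials. Let $H$ be the group generated by the values of the $\sigma_j$ on $\Lambda$. Substituting elements of $\Lambda$ into these identities shows that $H$ is perfect. It is nilpotent by Lemma~\ref{nilpotent}, hence trivial. So the generic value of each $\sigma_j$ is trivial, and $G=N_1$ is trivial.
\end{proof}

\begin{theorem}\label{simply}
The sheaf $\pi_1^{\AA^1}(X)$ is trivial.
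\end{theorem}

\begin{proof}
Put $G=\pi_1^{\AA^1}(X)$, and let $\widetilde X\to X$ be the universal covering, which exists by Theorem~\ref{connected}. Its restriction to $f^{-1}(U)=U\times\AA^1$ comes from $U$. A $G$-torsor on an open subset of $\AA^1_{k(x)}$ is generically trivial, so it extends to $\AA^1_{k(x)}$ and is trivial. After adding finitely many vertical lines to $\Gamma$, we may thus assume that $\widetilde X$ has a section $s$ over $f^{-1}(U)$.
\medskip

The residue of $s$ along $\Delta_i^\circ$, with respect to $\gamma_i$, is an element $\rho_i\in G_{-1}(C_i^\circ)$. By Proposition~\ref{structure}(2), $C_i^\circ$ is the complement of finitely many points $\tau=a$ in a line. Apply (R) to the sheaf $G_{-1}$ at these points, one after the other. This gives
\[
\rho_i(u)=\sigma_i(u)\prod_a\sigma_{i,a}(u,\tau-a)
\]
for a suitable order of the factors, where the $\sigma_i$ and $\sigma_{i,a}$ are symbols of weights $1$ and $2$. Let $N_1$ be the subsheaf defined by all these symbols. Lift $\tau$ to the local ring of $X$ along $\Delta_i$. Then $\sigma_i(\gamma_i)\prod_a\sigma_{i,a}(\gamma_i,\tau-a)$ lies in $N_1(k(X))$ and has residue $\rho_i$.
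\medskip

By (R), the section $s$ is therefore tame in every local trivialization of $\widetilde X$. By Proposition~\ref{subsheaf}(2), its image in $\widetilde X/N_1$ extends over every henselian local ring of $X$. By part (3), these extensions glue to a global section. Such a section is a $G$-equivariant map $\widetilde X\to G/N_1$. The source is $\AA^1$-connected and the target is $\AA^1$-invariant, so the map is constant. Equivariance forces $G=N_1$.
\medskip

Finally, $\operatorname{Hom}(G,M)=H^1(X,M)=0$ for every strictly $\AA^1$-invariant $M$, by Proposition~\ref{coh}. So Proposition~\ref{perfect} applies.
\end{proof}

\section{$\AA^1$-contractibility of threefolds with an additive group action}

We use two results on the quotient surface. If a topologically contractible smooth affine threefold has a nontrivial $\GG_a$-action, its algebraic quotient is a smooth contractible affine surface \cite{KS}. A smooth contractible affine surface of logarithmic Kodaira dimension $-\infty$ is isomorphic to $\AA^2$ \cite{MS,Fu}.

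\begin{theorem}\label{main}
Let $X$ be a smooth complex affine threefold with a nontrivial $\GG_a$-action, and let $S=\Spec\OO(X)^{\GG_a}$. The following are equivalent:
\begin{enumerate}
\item $X$ is $\AA^1$-contractible;
\item $X$ is $\AA^1$-connected and $X(\CC)$ is contractible;
\item $X$ is acyclic and $S\cong\AA^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Complex realization gives $(1)\Rightarrow(2)$. Under (2), the surface $S$ is smooth and contractible. It is $\AA^1$-uniruled by Lemma~\ref{uniruled}, hence isomorphic to $\AA^2$. This gives (3).
\medskip

Assume (3). By Theorems~\ref{connected} and~\ref{simply}, $X$ is $\AA^1$-simply connected. Let $n\geq2$, suppose that $\pi_j^{\AA^1}(X)$ is trivial for $j<n$, and put $M=\pi_n^{\AA^1}(X)$. The first Postnikov map $X\to K(M,n)$ induces the identity of $M$. It is null by Proposition~\ref{coh}, so $M=0$. Thus all $\AA^1$-homotopy sheaves of $X$ are trivial.
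\end{proof}

\begin{example}
The condition on $S$ cannot be omitted. If $S$ is a smooth contractible surface other than $\AA^2$, then $S\times\AA^1$ is topologically contractible and has a free $\GG_a$-action. It is not $\AA^1$-connected, by Lemma~\ref{uniruled}.
\end{example}

In two natural situations the condition on $S$ holds automatically, so that $\AA^1$-contractibility is a purely topological property.

\begin{corollary}\label{two}
Let $X$ be a smooth complex affine threefold. Assume one of the following:
\begin{enumerate}
\item $X$ has two nontrivial $\GG_a$-actions with different rings of invariants;
\item $X$ has a nontrivial $\GG_a$-action and is dominated by an affine space.
\end{enumerate}
Then $X$ is $\AA^1$-contractible if and only if $X(\CC)$ is contractible.
\end{corollary}

\begin{proof}
Suppose that $X(\CC)$ is contractible, and let $S$ be the quotient by one of the actions. In case (1), the two rings of invariants are algebraically closed in $\OO(X)$ and have transcendence degree $2$. So neither contains the other, and the general orbits of the second action are not contracted in $S$. In case (2), an affine space dominates $S$. In both cases $S$ is $\AA^1$-uniruled, hence isomorphic to $\AA^2$, and Theorem~\ref{main} applies. The converse follows from complex realization.
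\end{proof}

Case (1) covers all flexible threefolds and, more generally, all threefolds whose Makar-Limanov invariant has transcendence degree at most one.

\begin{corollary}\label{hyp}
Let $a\in k[x,z]$ be nonzero. Let $h\in k[x,z,t]$ have positive degree in $t$ modulo every prime factor of $a$. If the hypersurface
\[
X=\{a(x,z)\,y=h(x,z,t)\}\subset\AA^4
\]
is smooth and acyclic, then it is $\AA^1$-contractible.
\end{corollary}

\begin{proof}
The derivation $a\,\partial_t+(\partial_th)\,\partial_y$ is locally nilpotent on $\OO(X)$. Its kernel is $\OO(X)\cap k[x,z,a^{-1}]$. By the hypothesis on $h$, the image of $X\to\AA^2$ contains the generic point of each component of $\{a=0\}$. So the kernel is $k[x,z]$, and Theorem~\ref{main} applies.
\end{proof}

\begin{example}\label{KR}
Let $d,l,r,s\geq2$ be integers with $\gcd(r,ds)=1$. Put $\gamma=x^d+z^r$, and let $p\in k[x,z,t]$ be arbitrary. Consider
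\[
X=\{\gamma^{\,l}\,y=x+t^s+\gamma\,p(x,z,t)\}\subset\AA^4.
\]
At a singular point we would have $\gamma=t=0$, hence $x=z=0$. The differential of the equation there is $\pm dx$, so $X$ is smooth. The curve $\Gamma=\{\gamma=0\}$ is homeomorphic to $\CC$. Its preimage is the reduced surface
\[
\Delta=\{z^r+(-t^s)^d=0\}\times\AA^1,
\]
which is homeomorphic to $\CC^2$. So $H^*_\Gamma(\AA^2)\to H^*_\Delta(X)$ is an isomorphism. Since $X\setminus\Delta\cong(\AA^2\setminus\Gamma)\times\AA^1$, the threefold $X$ is acyclic. By Corollary~\ref{hyp}, it is $\AA^1$-contractible.

For $p=0$ these are the Koras--Russell threefolds of the second kind. The same argument with $\gamma=x$ and $h=x+z^r+t^s$ recovers the theorem of Dubouloz and Fasel over $\CC$.
\end{example}

Two problems remain outside the reach of these methods. A positive answer to the first would turn Theorem~\ref{main} into a characterization of all $\AA^1$-contractible smooth complex affine threefolds.

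\begin{question}
Does every $\AA^1$-contractible smooth complex affine threefold carry a nontrivial $\GG_a$-action?
\end{question}

The second concerns families. The fiberwise criterion of \cite{DMO} requires $\AA^1$-contractibility over every residue field of the base. Our proof uses that $k$ is algebraically closed in (H), in (M3) and in \eqref{MW}.

\begin{question}
Let $X$ be a smooth affine threefold with a nontrivial $\GG_a$-action over a subfield $k_0\subset\CC$. If $X_\CC$ is $\AA^1$-contractible, is $X$ already $\AA^1$-contractible over $k_0$?
\end{question}

\end{document}
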